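\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\proof}{\noindent{\sc Proof}: }
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathscr F}
\newcommand{\CC}{\mathscr C}
\newcommand{\DD}{\mathscr D}
\newcommand{\Hf}{H_{\rm f}}
\newcommand{\Pf}{P_{\rm f}}
\newcommand{\Hs}{H_{\rm s}}
\newcommand{\Ph}{\Pi_{\rm h}}
\newcommand{\Vh}{V_{\rm h}}
\newcommand{\HH}{\mathsf H}
\newcommand{\PP}{\mathsf P}
\newcommand{\ee}{{\rm e}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\Ran}{{\rm Ran}\,}
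\newcommand{\Tr}{{\rm Tr}\,}
\newcommand{\one}{{\bf 1}}

\title{The Bloch--Nordsieck law in semi-relativistic Pauli--Fierz models at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the bottom $E(P)$ of the spectrum of the fiber Hamiltonians
$$H(P)=\sqrt{(P-\Pf-eA)^2+m^2}-m+\Hf$$
of a spinless electron coupled to massless photons, without infrared cutoff. For every charge $e$, every $m>0$ and almost every $P\in\RR^3$, the spectral weight of $[E(P),E(P)+\lambda]$ in an infrared regular vector $\Phi$ is shown to be $(z(\Phi)+o(1))\lambda^\gamma$, where
$$\gamma=\frac{e^2}{2\pi^2}(\chi\coth\chi-1),\qquad \tanh\chi=|\nabla E(P)|,$$
and $z$ is a nonzero quadratic form of finite rank. This is the infraparticle singularity predicted by perturbation theory. The exponent has no corrections in $e$ other than those contained in the velocity $\nabla E(P)$. We also construct the dressed one-electron states and prove the Bloch--Nordsieck formula for the energy radiated after a sudden transfer of momentum. The results hold for the non-relativistic Pauli--Fierz model as well, for almost every $|P|<m$.
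\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Preliminary}
A charged particle cannot be separated from its soft photons. Bloch and Nordsieck \cite{bn} found that a deflected electron has probability zero of emitting finitely many photons. The resummation of perturbation theory in \cite{yfs} makes this quantitative: the probability that the emitted energy is below $\lambda$ behaves like $\lambda^\gamma$, where $\gamma$ depends only on the charge and on the initial and final velocities. In the same way the pole of the electron propagator should be replaced by a branch point. A particle with this property is called an infraparticle \cite{sch}.

The rigorous theory begins with Fr\"ohlich \cite{fr}. In the non-relativistic Pauli--Fierz model the fiber Hamiltonian of a moving electron has no ground state \cite{hh}. It acquires one in a coherent representation of the photon field. This was proved at weak coupling in \cite{cf,cfp}, and at arbitrary coupling for almost all subluminal momenta in \cite{hs}. The semi-relativistic model with spin was analyzed in \cite{ms}, and K\"onenberg and Matte \cite{km} proved both statements for it at weak coupling. These results show that the spectral measures have no atom at the bottom of the spectrum, but they do not determine what replaces the atom. We know of no proof of the power law in a model in which the electron recoils, even at weak coupling.

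Our starting point is Hiroshima's functional integral treatment of the spinless semi-relativistic model \cite{hir14}. Section 8 of that paper represents the semigroup of the fiber Hamiltonian. For the vacuum $\Omega$ the representation takes the form
\begin{equation}\label{fk}
(\Omega,\ee^{-tH(P)}\Omega)=\mathbb E\big[\ee^{-iP\cdot X_t}\ee^{-\frac{e^2}{2}W_t}\big],
\end{equation}
where $X_t$ is a subordinated Brownian motion and $W_t\ge0$ is its pair interaction. For $P\ne0$ the integrand oscillates, so the positivity arguments which control the confined model in \cite{hir14} are not available. We determine the large-time behaviour of such amplitudes by operator methods. The ultraviolet cutoff is kept fixed; see \cite{fut} for recent work on large cutoffs.

\subsection{Fiber Hamiltonians and infrared representations}
We treat two kinetic energies together. With $m>0$ let
$${\rm(SR)}\quad T(K)=\sqrt{K+m^2}-m,\qquad{\rm(NR)}\quad T(K)=K/2m,$$
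and set $H(P)=T((P-\Pf-eA)^2)+\Hf$ and $E(P)=\inf\sigma(H(P))$.

A charge with velocity $w$, $|w|<1$, carries a classical cloud $f_w(k)\sim|k|^{-3/2}$, which is not square integrable. The substitution $a(k)\to a(k)+f_w(k)$ turns $H(P)$ into an operator $H_w(P)$ with the same bottom of the spectrum, and $H_0(P)=H(P)$. For two velocities $v,w$ define
\begin{equation}\label{gamma}
\gamma(v,w)=\frac{e^2}{2\pi^2}(\chi\coth\chi-1),\qquad
\cosh\chi=\frac{1-v\cdot w}{\sqrt{(1-|v|^2)(1-|w|^2)}} .
\end{equation}
This is the exponent of \cite{yfs}. It is Lorentz invariant, although the model is not.

\subsection{Main results}
We call $P$ regular if $E$ is touched from below at $P$ by a paraboloid and by a cone of slope less than one (Definition \ref{regular}). Let $v=\nabla E(P)$. We prove the following, for every $e\in\RR$.
\begin{description}
\item[(a)] Almost every $P\in\RR^3$ is regular for (SR), and almost every $|P|<m$ is regular for (NR) (Theorem \ref{ae}).
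\item[(b)] At a regular $P$ the operator $H_v(P)$ has a ground state, of finite multiplicity (Theorem \ref{gs}).
\item[(c)] At a regular $P$, for $|w|<1$ and every infrared regular vector $\Phi$, the limit
\begin{equation}\label{law}
\lim_{\lambda\downarrow0}\lambda^{-\gamma(v,w)}\big\|\one_{[E(P),E(P)+\lambda]}(H_w(P))\Phi\big\|^2
\end{equation}
exists and is finite. It is a quadratic form in $\Phi$ whose rank is the multiplicity in (b) (Theorem \ref{main}).
\item[(d)] The law \eqref{law} applies to a dressed electron of velocity $w$ whose momentum is suddenly changed to $P$. We give conditions under which the coefficient is positive, for this state and for the vacuum (Theorems \ref{bnthm} and \ref{weak}).
\end{description}
The central result is (c). It puts no restriction on the size of $\gamma$. We now outline the arguments.

{\bf (a)} The function $E$ is semiconcave, and so has a tangent paraboloid almost everywhere. The use of this fact in place of perturbation theory is due to Hasler and Siebert \cite{hs}. For (SR) the velocity operator $V$ is bounded by one, which gives the cone at all momenta; see \cite{sas} for a related bound. We turn the paraboloid into the operator inequality
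\begin{equation}\label{keyintro}
\pm k\cdot(V-v)\le H_w(P)-E(P)+C|k|^2,\qquad k\in\RR^3.
\end{equation}
It says that the velocity of a state of energy $E(P)+\lambda$ equals $v$ up to $O(\sqrt\lambda)$. No spectral gap or non-degeneracy is needed.

{\bf (b)} We combine the pull-through formula \cite{fr} with a compactness argument in the spirit of \cite{gll}. For (NR) the existence statement is that of \cite{hs}. For (SR) it appears to be new beyond weak coupling.

{\bf (c)} The quantity in \eqref{law} is a probability of order $\lambda^\gamma$. A norm approximation of low-energy states with an error $\lambda^\epsilon$ cannot detect it when $\gamma$ is large. We therefore estimate the emission of any number of photons. With $b(k)=a(k)-f_v(k)+f_w(k)$ we deduce from \eqref{keyintro} that
\begin{equation}\label{ptintro}
\|b(k_1)\cdots b(k_n)\psi\|\le n!\prod_{i=1}^n\frac{C|e|}{|k_i|}\,\|\psi\|
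\end{equation}
whenever $\psi$ has energy at most $E(P)+\lambda$ and $|k_i|\ge C\lambda$. Many-photon bounds of this kind were obtained for ground states of the weakly coupled Nelson model in \cite{dp}. By \eqref{ptintro}, the exponential series which converts the cloud $f_v$ into $f_w$ converges on soft modes, and it produces the factor $\lambda^{\gamma/2}$ with a controlled \emph{relative} error. The remaining photons, of energy $O(\lambda)$, decouple and are treated exactly.

{\bf (d)} By \eqref{ptintro} the ground states in (b) are infrared regular, so (c) applies to them.

The paper is arranged as follows. Section 2 defines the operators. Section 3 proves (a) and \eqref{keyintro}, and Section 4 proves \eqref{ptintro}. In Section 5 we separate the soft photons and prove (b). Sections 6 and 7 contain (c) and (d). Section 8 records consequences and limitations, and domain questions are settled in the Appendix.

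\section{Pauli--Fierz models at fixed total momentum}
\subsection{Fiber Hamiltonians}
Fix $\Lambda>0$ and let $\FF$ be the boson Fock space over $L^2(\{|k|\le\Lambda\}\times\{1,2\})$, with vacuum $\Omega$. The polarization index is suppressed, and $\int\dd k$ includes the sum over it. Let
$$N=\dG(1),\qquad \Hf=\dG(|k|),\qquad \Pf=\dG(k),\qquad \CC=\bigcap_{r\ge1} D(N^r).$$
For real $g\in L^2$ put $\phi(g)=a^\dagger(g)+a(g)$ and $W(g)=\ee^{a^\dagger(g)-a(g)}$, so that $W(g)^*a(k)W(g)=a(k)+g(k)$. With $\|g\|_*=\||k|^{-1/2}g\|$ we have $\|\phi(g)u\|\le C\|g\|_*\|(\Hf+1)^{1/2}u\|$.

\begin{assumption}
The form factor $\rho$ is real, radial and measurable, and $|\rho(k)-1|\le C|k|$.
\end{assumption}
The sharp cutoff $\rho=1$ is included. With real transverse polarization vectors $\epsilon(k)$ set
$$G(k)=\frac{\rho(k)\epsilon(k)}{\sqrt{2(2\pi)^3|k|}},\qquad A=\phi(G).$$

We need a slightly larger family of operators. For $p\in\RR^3$ and real functions $\theta=(\theta_1,\theta_2,\theta_3)$ and $\eta$ with finite norms $\|\cdot\|_*$, let
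$$\Pi=p-\Pf-\phi(\theta),\qquad K=\sum_{\mu}\Pi_\mu^2,\qquad \HH[p,\theta,\eta]=T(K)+\Hf+\phi(\eta),$$
and $R_s=(K+s)^{-1}$ for $s\ge m^2$. For (SR) we use, on $\CC$, the formula
\begin{equation}\label{root}
T(K)+m=\int_{m^2}^\infty\Big(\frac1{s-m^2}-R_s\Big)\dd\nu(s),\qquad \dd\nu(s)=\frac{\sqrt{s-m^2}}{\pi}\dd s .
\end{equation}
Note that $s^{-a}$ is $\nu$-integrable for $a>3/2$, and that for unit vectors $n$
\begin{equation}\label{elem}
\|R_s^{1/2}\|\le s^{-1/2},\qquad\|n\cdot\Pi R_s^{1/2}\|\le1 .
\end{equation}

\begin{lemma}\label{domain}
The following hold with constants which depend only on $m$, $\Lambda$ and a bound for the norms $\|\cdot\|_*$.
\begin{description}
\item[(1)] $K$ and $\HH$ map $\CC$ into itself and are essentially self-adjoint on it. Moreover $T(K)+\frac12\Hf\le\HH+C$ and $\|(N+1)^rR_s(N+1)^{-r}\|\le C_r/s$.
\item[(2)] If $\delta=|p-p'|+\|\theta-\theta'\|_*+\|\eta-\eta'\|_*$ is small, then $\pm(\HH'-\HH)\le C\delta(\HH+C)$.
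\end{description}
\end{lemma}
The proof is in the Appendix. Closures are denoted by the same symbols.

\begin{definition}
{\bf (Fiber Hamiltonian)} $H(P)=\HH[P,eG,0]$ and $E(P)=\inf\sigma(H(P))$.
\end{definition}

\subsection{Infrared representations}
For $|w|<1$ let $\omega_w(k)=|k|-k\cdot w$ and $f_w=e\,w\cdot G/\omega_w$. The substitution $a\to a+f_w$ gives
\begin{align*}
\Pi_w&=P-\Pf-\phi(eG+kf_w)-\int(kf_w^2+2eGf_w)\dd k,\\
H_{{\rm f},w}&=\Hf+\phi(|k|f_w)+\int|k|f_w^2\dd k\ \ge0,\\
H_w(P)&=T(\Pi_w^2)+H_{{\rm f},w}.
\end{align*}
Up to a constant this belongs to the family $\HH$. If $f_w$ is replaced by $f_w\one_{|k|\ge\sigma}$, the operator becomes unitarily equivalent to $H(P)$. Letting $\sigma\to0$ in Lemma \ref{domain}(2), we obtain
\begin{equation}\label{sameE}
\inf\sigma(H_w(P))=E(P).
\end{equation}

Let $\FF_\tau$ be the subspace of vectors with no photon in $\{|k|<\tau\}$, and let $\PP_\tau$ be the projection onto it.
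\begin{definition}\label{irreg}
{\bf (Infrared regular vectors)} $\DD$ is the space of $\Phi\in\FF$ for which there are $\tau_\Phi>0$ and constants $c_n$ such that
$$\int_{|k_1|,\dots,|k_n|<\tau}\|a(k_1)\cdots a(k_n)\Phi\|^2\dd k_1\cdots\dd k_n\le c_n\tau^n,\qquad n\ge1,\quad\tau\le\tau_\Phi .$$
\end{definition}
The left side is the $n$th factorial moment of the number of photons with $|k|<\tau$. The space $\DD$ contains $\Omega$ and every $\FF_\tau$, so it is dense.

For velocities $v,w$ put $f=f_v-f_w$, $f_\sigma=f\one_{|k|\ge\sigma}$, $f_{\sigma,\tau}=f_\sigma-f_\tau$, and
$$d(\sigma)=\|f_\sigma\|^2,\qquad \mathcal N(t)=\exp\Big(-\int f^2(1-\ee^{-t\omega_v})\dd k\Big).$$
(A subscript $\sigma$ or $\tau$ on $f$ always denotes this truncation.)

\begin{lemma}\label{exponent}
With $\gamma=\gamma(v,w)$ we have $d(\sigma)=\gamma\log(1/\sigma)+O(1)$ for $\sigma\le\Lambda$, and $t^\gamma\mathcal N(t)\to c$ as $t\to\infty$ for some $c\in(0,\infty)$.
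\end{lemma}
\proof
Let $n=k/|k|$. Summed over polarizations, $f^2$ equals $e^2\rho^2/(2(2\pi)^3|k|^3)$ times
$$\frac{2(1-v\cdot w)}{(1-n\cdot v)(1-n\cdot w)}-\frac{1-|v|^2}{(1-n\cdot v)^2}-\frac{1-|w|^2}{(1-n\cdot w)^2}.$$
The average of this expression over $n$ is Lorentz invariant. Evaluating it at $w=0$ gives $2(\chi\coth\chi-1)$. Both claims follow by integrating over $|k|$.
\qed

\section{The mass shell}
\subsection{Velocity operator}
Let $V=V(P)$ be $\Pi/m$ for (NR) and $2\int R_s\Pi R_s\dd\nu(s)$ for (SR). It is defined in this way for every member of the family $\HH$.

\begin{lemma}\label{velocity}
With errors in operator norm and constants depending only on $m$,
$$H_w(P+k)=H_w(P)+k\cdot V(P)+O(|k|^2),\qquad V(P+k)=V(P)+O(|k|).$$
For (SR) and $|n|=1$ we have $\pm n\cdot V\le K^{1/2}(K+m^2)^{-1/2}$.
\end{lemma}
\proof
The case (NR) is clear. For (SR), $\nabla_PR_s=-2R_s\Pi R_s$, and by \eqref{elem} the second derivatives of $R_s$ are $O(s^{-2})$. Insert this in \eqref{root}. Since $(n\cdot\Pi)^2\le K$, the Heinz inequality gives $\pm n\cdot\Pi\le K^{1/2}$. Finally $2\int R_s^2\dd\nu=(K+m^2)^{-1/2}$.
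\qed

\subsection{Regular momenta}
\begin{definition}\label{regular}
Let $M<\infty$ and $\beta<1$. A momentum $P$ is $(M,\beta)$-regular if there is $v\in\RR^3$ such that, for all $k\in\RR^3$,
\begin{align}
E(P+k)&\ge E(P)+v\cdot k-M|k|^2,\label{parab}\\
E(P+k)&\ge E(P)-\beta|k|.\label{cone}
\end{align}
It is regular if this holds for some $M$ and $\beta$.
\end{definition}
By Lemma \ref{velocity}, $C|P|^2-E(P)$ is convex. So at a regular point $E$ is differentiable, $v=\nabla E(P)$ and $|v|\le\beta$.

\begin{theorem}\label{ae}
{\bf (Regular momenta)} For every $e$, almost every $P\in\RR^3$ is regular for {\rm(SR)}, and almost every $|P|<m$ is regular for {\rm(NR)}. Given $\delta>0$ and $p>0$ (with $p<m$ for {\rm(NR)}), there are $M,\beta$ such that for all $|e|\le1$ the $(M,\beta)$-regular momenta fill the ball $|P|\le p$ up to a set of measure $\delta$.
\end{theorem}
\proof
Let $u=C|P|^2-E$. Then $\mu=\Delta u$ is a positive measure. Its mass on a ball is bounded uniformly for bounded $e$, because $0\le E(P)\le C(1+|P|^2)$. Put $\mu^*(P)=\sup_{r\le2}r^{-3}\mu(B(P,r))$.

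At a point of differentiability, $k\mapsto u(P+k)-u(P)-k\cdot\nabla u(P)$ is convex and nonnegative. Its mean over the sphere of radius $r\le2$ is
$$\int_0^r\frac{\mu(B(P,t))}{4\pi t^2}\dd t\le\mu^*(P)r^2.$$
Its value at $k$ is at most eight times its mean over the ball of radius $2|k|$. This gives \eqref{parab} for $|k|\le1$ with $M=C\mu^*(P)$. For $|k|\ge1$ use $E\ge0$ and enlarge $M$. By the maximal inequality, the set where $|P|\le p$ and $\mu^*(P)>L$ has measure at most $C_p/L$. It remains to prove \eqref{cone}.

For (SR), Lemma \ref{velocity} gives $n\cdot V\le1-\frac12m^2(T+m)^{-2}$. Apply this and Jensen's inequality to a minimizing sequence for $H(P')$. We find that the upper directional derivatives of $E$ at $P'$ are at most $1-\frac12m^2(E(P')+m)^{-2}$. If $E(P+k)<E(P)$, integrate from $P+k$ towards $P$ until $E$ first reaches $E(P)$. This yields \eqref{cone} at every $P$, with $\beta=1-\frac12m^2(E(P)+m)^{-2}$.

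For (NR), \eqref{cone} holds with $\beta=|P|/m$; we recall the argument (cf.\ \cite{lms}). The function $E$ is radial, and $E(0)\le E(P)$ by the functional integral representation \cite{hir07}. Hence $F(r)=r^2/2m-E(r)+E(0)$ is even and convex, with $0\le F(r)\le r^2/2m$. Let $r=|P|$ and $r'=|P+k|$. If $r'\le r$, then $F(r')\le F(r)$. If $r\le r'\le2r$, then $F(r')-F(r)\le2r(r'-r)/m$. If $r'\ge2r$, then $E(r')-E(r)\ge-r^2/2m$. In each case $E(r')-E(r)\ge-r|r'-r|/m$.
\qed

\begin{remark}
{\rm Photons with $|k|>\Lambda$ may be added to the model. They are conserved, and by \eqref{cone} the sectors containing them have spectrum above $E(P)+(1-\beta)\Lambda$. They do not affect our results.}
\end{remark}

\subsection{The velocity of low-energy states}
From now on $P$ is $(M,\beta)$-regular, $v=\nabla E(P)$ and $|w|<1$. We write
\begin{gather*}
E=E(P),\qquad H=H_w(P)-E\ge0,\qquad Q_\lambda=\one_{[0,\lambda]}(H),\qquad\kappa=\frac2{1-\beta},\\
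\theta=eG+kf_v,\qquad b(k)=a(k)-f(k),\qquad\gamma=\gamma(v,w).
\end{gather*}
Then
\begin{equation}\label{sizes}
v\cdot\theta=|k|f_v,\qquad|\theta(k)|\le C|e||k|^{-1/2},\qquad|f(k)|\le C|e||k|^{-3/2}.
\end{equation}
Constants $C$ depend only on $\Lambda,\rho,m,M,\beta$ and on upper bounds for $|e|$, $|P|$ and $(1-|w|)^{-1}$.

\begin{lemma}\label{key}
For $\omega>0$,
\begin{equation}\label{keyeq}
\|(H+\omega)^{-1/2}(V-v)(H+\omega)^{-1/2}\|\le C\omega^{-1/2}.
\end{equation}
Let $|q|\le\omega$ and $D=H_w(P-q)-E+\omega$. Then $D\ge(1-\beta)\omega$. If $\omega\le1$, then $C^{-1}(H+\omega)\le D\le C(H+\omega)$. If $\omega\ge1$, then $\|D^{-1/2}V(P-q)\|\le C$.
\end{lemma}
\proof
By \eqref{sameE}, \eqref{parab} and Lemma \ref{velocity},
$$v\cdot k-M|k|^2\le H_w(P+k)-E\le H+k\cdot V+C|k|^2 .$$
This is \eqref{keyintro}, and $|k|=\sqrt\omega$ gives \eqref{keyeq}. The bound $D\ge(1-\beta)\omega$ is \eqref{cone}.

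For $\omega\le1$, taking $k=2q$ in \eqref{keyintro} gives $\frac12H-C\omega\le D\le\frac32H+C\omega$. Combine the first inequality with $D\ge(1-\beta)\omega$. For $\omega\ge1$, the velocity is bounded for (SR), while for (NR) we have $\sum_\mu V_\mu(P-q)^2\le C(D+E)\le CD$.
\qed

\section{Pull-through estimates of all orders}
For a finite set $S$ of indices and photon variables $(k_i)_{i\in S}$ let
$$b_S=\prod_{i\in S}b(k_i),\qquad k_S=\sum_{i\in S}k_i,\qquad\omega_S=\sum_{i\in S}|k_i|,\qquad D_S=H_w(P-k_S)-E+\omega_S ,$$
and $\theta_i=\theta(k_i)$. A superscript $S$ means that $P$ is replaced by $P-k_S$. We write $\Pi$ for $\Pi_w$.

\begin{lemma}\label{comm}
On $\CC$ we have
\begin{equation}\label{commeq}
b_SH=D_Sb_S+\sum_{\emptyset\ne I\subset S}J_{S,I}\,b_{S\setminus I},
\end{equation}
where
\begin{align}
&J_{S,\{i\}}=-\theta_i\cdot(V^S-v)+O(|\theta_i||k_i|),\label{J1}\\
&\|J_{S,I}\|\le C^{|I|}|I|!\prod_{i\in I}|\theta_i|\qquad(|I|\ge2).\label{J2}
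\end{align}
The operators $J_{S,I}^*$ map $\CC$ into itself, with bounds which are uniform for $|k_i|\ge\sigma>0$.
\end{lemma}
\proof
The canonical commutation relations and \eqref{sizes} give
$$b_S\Pi=\Pi^Sb_S-\sum_i\theta_ib_{S\setminus i},\qquad
b_SH_{{\rm f},w}=(H_{{\rm f},w}+\omega_S)b_S+\sum_iv\cdot\theta_i\,b_{S\setminus i}.$$
Therefore
$$b_SK=K^Sb_S-\sum_i\theta_i\cdot(\Pi^S+\Pi^{S\setminus i})b_{S\setminus i}+\sum_{i\ne j}\theta_i\cdot\theta_j\,b_{S\setminus\{i,j\}}.$$
This proves the lemma for (NR). For (SR) it implies
$$b_SR_s=R_s^S\Big(b_S+\sum_i\theta_i\cdot(\Pi^S+\Pi^{S\setminus i})b_{S\setminus i}R_s-\sum_{i\ne j}\theta_i\cdot\theta_j\,b_{S\setminus\{i,j\}}R_s\Big).$$
By iteration $b_SR_s=\sum_{I\subset S}R_s^{S,I}b_{S\setminus I}$. Here $R_s^{S,I}$ is a sum of at most $2^{|I|}|I|!$ chains of resolvents, in which each link removes one or two indices of $I$.

Place a link between the square roots of its two neighbouring resolvents. By \eqref{elem} it then has norm at most $2|\theta_i|s^{-1/2}$ in the first case and $|\theta_i||\theta_j|s^{-1}$ in the second. Hence
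$$\|R_s^{S,I}\|\le4^{|I|}|I|!\,s^{-1-|I|/2}\prod_{i\in I}|\theta_i|.$$
Integration against $\nu$ gives \eqref{J2}. For one index, the resolvent identity and \eqref{elem} give
$$R_s^{S,\{i\}}=R_s^S\,\theta_i\cdot(\Pi^S+\Pi^{S\setminus i})R_s^{S\setminus i}=2R_s^S\,\theta_i\cdot\Pi^SR_s^S+O(|\theta_i||k_i|s^{-2}),$$
and \eqref{J1} follows. Every chain with $I\ne\emptyset$ contains at least two resolvents. By Lemma \ref{domain}(1) the integrals over $s$ therefore converge on $\CC$ with any power of $N$ as weight. This proves the last assertion.
\qed

\begin{proposition}\label{pt}
{\bf (Emission of $n$ photons)} Let $\lambda\ge0$, $\sigma>0$ and $\sigma\ge\kappa\lambda$. For $\psi\in\Ran Q_\lambda$ and almost all $k_1,\dots,k_n$ with $|k_i|\ge\sigma$,
$$\|b(k_1)\cdots b(k_n)\psi\|\le n!\prod_{i=1}^n\frac{C|e|}{|k_i|}\,\|\psi\| .$$
The constant does not depend on $n$, $\lambda$ or $\sigma$.
\end{proposition}
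\proof
We show by induction on $n=|S|$ that $b_S\psi=B_S\psi$ almost everywhere, where $B_S$ is an operator on $\Ran Q_\lambda$ for which
$$y_S=\omega_S^{-1/2}\|D_S^{1/2}B_S\|$$
obeys the stated bound. This suffices, since $\|B_S\|\le Cy_S$. Put $B_\emptyset=Q_\lambda$ and $y_\emptyset=1$.

By the induction hypothesis $b_{S\setminus i}\psi$ lies in $D(\Hf^{1/2})$, with a bound uniform in the $k_j$. So $\psi\mapsto b_S\psi$ is a bounded map from $\Ran Q_\lambda$ into $L^2(\{|k|\ge\sigma\}^n;\FF)$. Pair \eqref{commeq} with a vector of $\CC$ and a test function of the $k_i$. Each term is then the scalar product of $\psi$ or $H\psi$ with a fixed vector, so the paired identity extends from the core $\CC$ to $\psi\in\Ran Q_\lambda$. Since $\CC$ is also a core for $D_S$, we conclude that almost everywhere
$$D_Sb_S\psi=b_SH\psi-U_S\psi,\qquad U_S=\sum_{\emptyset\ne I\subset S}J_{S,I}B_{S\setminus I}.$$
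Now $\|D_S^{-1}\|\,\|HQ_\lambda\|\le\frac12$. We may therefore iterate, and the remainder tends to zero in $L^2$. This gives $b_S\psi=B_S\psi$ with
\begin{equation}\label{BS}
B_S=-\sum_{j\ge0}D_S^{-j-1}U_SH^jQ_\lambda,\qquad y_S\le2\omega_S^{-1/2}\|D_S^{-1/2}U_S\| .
\end{equation}

Consider a term with $I=\{i\}$. If $\omega_S\le1$, Lemma \ref{key} shows that
$$\|(H+\omega_S)^{1/2}B_{S\setminus i}\|\le C\omega_S^{1/2}y_{S\setminus i}.$$
(For $n=1$ this follows from $\lambda\le\omega_S$.) Since $V^S=V+O(\omega_S)$, \eqref{J1} and \eqref{keyeq} then give
$$\|D_S^{-1/2}J_{S,\{i\}}B_{S\setminus i}\|\le C|\theta_i|y_{S\setminus i}.$$
If $\omega_S\ge1$, the same bound follows from the last statement of Lemma \ref{key}.

For $|I|\ge2$ use \eqref{J2} and $\|D_S^{-1/2}\|\le C\omega_S^{-1/2}$. We have
$$\omega_S^{-1/2}\le|k_i|^{-1/2},\qquad\omega_S^{-1}\le C^{|I|}\prod_{i\in I}|k_i|^{-1/2}\quad(|I|\ge2).$$
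With \eqref{sizes} we arrive at
$$y_S\le\sum_{\emptyset\ne I\subset S}|I|!\prod_{i\in I}\frac{C_0|e|}{|k_i|}\;y_{S\setminus I},$$
where $C_0$ is independent of $n$. Since $\sum_{j=1}^n\binom nj j!\,(n-j)!\,2^{n-j}\le2^nn!$, the bound $y_S\le n!\prod_i(2C_0|e|/|k_i|)$ propagates.
\qed

\section{Soft photons and dressed ground states}
\subsection{Separation of the soft photons}
Let $\sigma>0$ be small. Write $\FF$ as the tensor product of the Fock spaces of the hard modes $|k|\ge\sigma$ and the soft modes $|k|<\sigma$. The hard factor is identified with $\FF_\sigma$. On the soft factor define, by expanding $b=a-f$,
$$Y=\int_{|k|<\sigma}\big(k\,b^\dagger b+\theta(b^\dagger+b)\big)\dd k,\qquad\Hs=\int_{|k|<\sigma}\omega_v\,b^\dagger b\dd k .$$
By \eqref{sizes}, the operators $\Ph=\Pi+Y$ and $H_{{\rm f},w}-\Hs-v\cdot Y$ act on the hard factor only. Put
$$h(P)=T(\Ph^2)+H_{{\rm f},w}-\Hs-v\cdot Y,$$
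and let $\Vh$ be its velocity operator. Then
\begin{equation}\label{split}
H_w(P)=h(P)+\Hs+T((\Ph-Y)^2)-T(\Ph^2)+v\cdot Y .
\end{equation}
Expressed through $b$, the operator $h$ does not depend on $w$. Hence
\begin{equation}\label{hconj}
h=W(f_\sigma)\,h^{(v)}\,W(f_\sigma)^*,
\end{equation}
where $h^{(v)}$ is the operator obtained for $w=v$.

\begin{lemma}\label{taylor}
Let $X\in D(h)$, and let $\xi\in\CC$ be a soft vector with $\|Y_{\mu_1}\cdots Y_{\mu_j}\xi\|\le\alpha\sigma^j$ for $0\le j\le4$. Then
\begin{align*}
&\|(H_w(P)-h-\Hs+(\Vh-v)\cdot Y)X\otimes\xi\|\le C\alpha\sigma^2\|X\|,\\
&\|(V-\Vh)X\otimes\xi\|\le C\alpha\sigma\|X\| .
\end{align*}
These bounds remain valid if $P$ is replaced by any $p\in\RR^3$, with $v$ kept fixed. In particular
\begin{equation}\label{hlower}
h(p)\ge E(p)-C\sigma^2 .
\end{equation}
\end{lemma}
\proof
For (NR) the two operators are $Y^2/2m$ and $-Y/m$. For (SR) let $R=(\Pi^2+s)^{-1}$, $R_0=(\Ph^2+s)^{-1}$ and $\Delta=-2\Ph\cdot Y+Y^2$. On $\CC$,
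\begin{align*}
R-R_0-2R_0\,\Ph\cdot YR_0&=-R_0Y^2R_0+R\Delta R_0\Delta R_0,\\
R\Pi R-R_0\Ph R_0&=-R\Pi R\Delta R_0-RYR_0-R\Delta R_0\Ph R_0 .
\end{align*}
Each $Y_\mu$ commutes with $R_0$ and $\Ph$, so all the factors $Y$ can be moved onto $\xi$. By \eqref{elem}, the right sides applied to $X\otimes\xi$ are $O(\alpha\sigma^2s^{-2}\|X\|)$ and $O(\alpha\sigma s^{-2}\|X\|)$. Integrate against $\nu$, use \eqref{split}, and pass from a core to $D(h)$.

For \eqref{hlower} take $w=v$ and $\xi=\Omega$. The expectations of $Y$ and $\Hs$ vanish, so the claim follows from \eqref{sameE} and \eqref{hconj}.
\qed

The soft dynamics is explicit. Differentiation in $t$ shows that $\xi_t=\ee^{-t\Hs}\Omega$ is a multiple of the coherent vector with amplitude $(1-\ee^{-t\omega_v})f\one_{|k|<\sigma}$, and that
\begin{equation}\label{xi}
\|\xi_t\|^2=\exp\Big(-\int_{|k|<\sigma}f^2(1-\ee^{-2t\omega_v})\dd k\Big).
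\end{equation}
Conjugate $Y_\mu$ and $\Hs$ by the Weyl operator of this amplitude. Each becomes $\dG(g_1)+\phi(g_2)+g_3$, where $\|g_1\|_\infty$, $\|g_2\|$ and $|g_3|$ are $O(\sigma)$. So any product of $j$ such operators maps $\xi_t$ to a vector of norm at most $C_j\sigma^j$, uniformly in $t$.

\begin{proposition}\label{factor}
{\bf (Factorization)} For $X\in\FF_\sigma$ and $t>0$,
$$\|\ee^{-tH}(X\otimes\Omega)-\ee^{-t(h-E)}X\otimes\xi_t\|\le C\sigma^{1/2}\ee^{C\sigma t}\|X\| .$$
Consequently
\begin{equation}\label{compare}
\Big|\,\|\ee^{-tH}W(f_\sigma)X\|-\|\ee^{-t(H_v(P)-E)}X\|\,\|\xi_t\|\,\Big|\le C\sigma^{1/2}\ee^{C\sigma t}\|X\| .
\end{equation}
\end{proposition}
\proof
We may assume that $X\in D(h)$. Let $X_t=\ee^{-t(h-E)}X$, and let
$$u_t=\ee^{-tH}(X\otimes\Omega)-X_t\otimes\xi_t .$$
Then $\dot u_t=-Hu_t-r_t$, and by Lemma \ref{taylor}
$$r_t=-\sum_\mu(V_\mu-v_\mu)(X_t\otimes Y_\mu\xi_t)+O(\sigma^2\|X_t\|).$$
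By \eqref{hlower}, $h-E+\sigma\ge\sigma/2$. Using Lemma \ref{taylor} again, together with $\pm(\Vh)_\mu\le C(h-E+1)$, we get
$$\|(H+\sigma)^{1/2}X_t\otimes Y_\mu\xi_t\|^2\le C\sigma^2(X_t,(h-E+\sigma)X_t).$$
Hence \eqref{keyeq} yields $\|(H+\sigma)^{-1/2}r_t\|^2\le C\sigma(X_t,(h-E+\sigma)X_t)$. It follows that
$$\frac{\rm d}{{\rm d}t}\|u_t\|^2\le2\sigma\|u_t\|^2+C\sigma(X_t,(h-E+\sigma)X_t).$$
By the spectral theorem $\int_0^t(X_s,(h-E+\sigma)X_s)\dd s\le\frac12\ee^{2\sigma t}\|X\|^2$. Gronwall's inequality gives the first claim.

Apply it once to $W(f_\sigma)X$, and once to $X$ with $w=v$, in which case $\xi_t=\Omega$. By \eqref{hconj} we obtain \eqref{compare}.
\qed

\subsection{Ground states}
Let $\Theta$ be the projection onto $\ker(H_v(P)-E)$.

\begin{theorem}\label{gs}
{\bf (Dressed one-electron states)} If $P$ is regular, then $1\le\dim\Ran\Theta<\infty$. Every $\Psi\in\Ran\Theta$ satisfies
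\begin{equation}\label{gsbound}
\|a(k_1)\cdots a(k_n)\Psi\|\le n!\prod_{i=1}^n\frac{C|e|}{|k_i|}\,\|\Psi\|,
\end{equation}
and therefore belongs to $\DD$.
\end{theorem}
\proof
Take $w=v$, so that $b=a$. The bound \eqref{gsbound} is Proposition \ref{pt} with $\lambda=0$. Let $\psi\in\Ran Q_\lambda$ be a unit vector and let $\sigma\ge\kappa\lambda$ be small. Let $\varrho_\psi$ be the partial trace of $|\psi\rangle\langle\psi|$ over the soft modes, regarded as an operator on $\FF_\sigma\subset\FF$.

{\it Step 1.} We claim that there is a finite rank projection $\mathcal P$, independent of $\psi$ and of small $\sigma$, with
\begin{equation}\label{tight}
\Tr\varrho_\psi\mathcal P\ge3/4 .
\end{equation}
Proposition \ref{pt} gives $\Tr\varrho_\psi N\le C$ and $\int_{\sigma\le|k|<\delta}\|a(k)\psi\|^2\dd k\le C\delta$. For $n=1$ the source in \eqref{BS} is $\theta(k)\cdot J_kQ_\lambda$, where
$$J_k=v-\frac{2\Pi-k}{2m}\ \ {\rm(NR)},\qquad J_k=v-\int R_s(P-k)(2\Pi-k)R_s(P)\dd\nu(s)\ \ {\rm(SR)}.$$
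Both $J_kQ_\lambda$ and $D_{\{k\}}^{-1}$ are bounded and Lipschitz in $k$ on $\delta\le|k|\le\Lambda$. So on this set $a(k)\psi=\theta(k)\cdot\tilde B_k\psi$, where $\tilde B_k$ is bounded and Lipschitz, uniformly for $\sigma\le\delta$.

Divide the set into small cells. Let $\pi$ be the projection onto the span of the functions $\theta_\mu\one_{\rm cell}$. Approximating $\tilde B_k$ by a step function, we see that $\Tr\varrho_\psi\dG(1-\pi)$ is as small as we please when $\delta$ and then the cells are chosen small. Put $\mathcal P=\Gamma(\pi)\one_{N\le n}$ with $n$ large. Then \eqref{tight} follows from $1-\mathcal P\le\dG(1-\pi)+N/n$.

For $\lambda=0$ we let $\sigma\to0$ and find that $\|\mathcal P\Psi\|^2\ge\frac34\|\Psi\|^2$ on $\Ran\Theta$. Hence $\Ran\Theta$ is finite dimensional.

{\it Step 2.} By \eqref{sameE}, $Q_\lambda\ne0$ for every $\lambda>0$. Take $\sigma=\kappa\lambda$ and let $\lambda\to0$. Let $q$ and $\varepsilon\ge|q|$ be the total momentum and the free energy of the soft photons. Switching off their coupling turns $H_v(P)$ into
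$$H'=h(P-q)+\varepsilon .$$
By Lemma \ref{domain}(2), $(\psi,H'\psi)\le E+o(1)$. By \eqref{hlower} and \eqref{cone}, $H'\ge E+(1-\beta)\varepsilon-C\sigma^2$. Thus $(\psi,\varepsilon\psi)\to0$.

Choose $\delta_\lambda\to0$ so slowly that $\psi'=\one_{\varepsilon\le\delta_\lambda}\psi$ satisfies $\|\psi-\psi'\|\to0$. Since $H'$ commutes with $\varepsilon$, we have $(\psi',(H'-E)\psi')\le o(1)$. On $\psi'$ we have $|q|\le\delta_\lambda$. So Lemma \ref{domain}(2) gives $\Tr\varrho_{\psi'}H\to0$. For any fixed $\delta>0$, \eqref{tight} then implies
$$\sqrt{3/4}\le\|\mathcal PQ_\delta\|+(\Tr\varrho_{\psi'}(1-Q_\delta))^{1/2}+o(1)=\|\mathcal PQ_\delta\|+o(1).$$
As $\delta\to0$, $Q_\delta\to\Theta$ strongly. Since $\mathcal P$ has finite rank, $\mathcal P\Theta\ne0$.
\qed

\section{The threshold law}
\begin{theorem}\label{main}
{\bf (Infraparticle singularity)} Let $e\in\RR$ and $m>0$. Let $P$ be regular, $v=\nabla E(P)$, $|w|<1$ and $\gamma=\gamma(v,w)$. There is a nonnegative quadratic form $Z$ on $\DD$, of rank $\dim\ker(H_v(P)-E(P))\in[1,\infty)$, such that for every $\Phi\in\DD$
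\begin{align}
&\lim_{t\to\infty}t^\gamma\big(\Phi,\ee^{-t(H_w(P)-E(P))}\Phi\big)=c\,Z(\Phi),\label{time}\\
&\lim_{\lambda\downarrow0}\lambda^{-\gamma}\big\|\one_{[E(P),E(P)+\lambda]}(H_w(P))\Phi\big\|^2=\frac{c\,Z(\Phi)}{\Gamma(1+\gamma)} .\label{energy}
\end{align}
Here $c$ is the constant of Lemma \ref{exponent}. If $\Phi\in\FF_{\tau_1}$ for some $\tau_1>0$, then
\begin{equation}\label{Zformula}
Z(\Phi)=\lim_{\tau\to0}\ee^{d(\tau)}\|\Theta W(-f_\tau)\Phi\|^2 .
\end{equation}
\end{theorem}
We first estimate overlaps with low-energy states.

\subsection{Overlaps}
Let $g=f_{\sigma,\tau}$, and let $X$ have no photon in $\{\sigma\le|k|<\tau\}$. Then
$$W(-g)X=\ee^{-\|g\|^2/2}\sum_{n\ge0}\frac{(-1)^n}{n!}a^\dagger(g)^nX,\qquad W(g)a^\dagger(g)=b^\dagger(g)W(g).$$
Hence, for $\psi$ in the domain of all powers of $b(g)$,
\begin{equation}\label{series}
(X,\psi)=\ee^{-\|g\|^2/2}\sum_{n\ge0}\frac{(-1)^n}{n!}\big(W(g)X,b(g)^n\psi\big).
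\end{equation}
By Lemma \ref{exponent}, $\ee^{-\|g\|^2/2}$ is comparable to $(\sigma/\tau)^{\gamma/2}$. If $\psi\in\Ran Q_\lambda$ and $\sigma=\kappa\lambda$, then Proposition \ref{pt} gives
\begin{equation}\label{x}
\|b(g)^n\psi\|\le n!\,x(g)^n\|\psi\|,\qquad x(g)=C|e|\int\frac{|g(k)|}{|k|}\dd k\le Ce^2\tau^{1/2}.
\end{equation}
Fix $\tau_0\le\min(\Lambda,1/3)$ so small that $x(g)\le1/4$ for $\tau\le\tau_0$.

\begin{lemma}\label{overlap}
Let $\sigma=\kappa\lambda\le\tau\le\tau_1\le\tau_0$, and let $X$ have no photon in $\{\sigma\le|k|<\tau_1\}$. Then
\begin{align}
&\|Q_\lambda X\|\le C(\lambda/\tau_1)^{\gamma/2}\|X\|,\label{ov1}\\
&\big\|Q_\lambda\big(X-\ee^{-\|f_{\sigma,\tau}\|^2/2}W(f_{\sigma,\tau})X\big)\big\|\le C\tau^{1/2}(\lambda/\tau_1)^{\gamma/2}\|X\| .\label{ov2}
\end{align}
\end{lemma}
\proof
The first bound follows from \eqref{series} and \eqref{x}. For the second let $g_1=f_{\tau,\tau_1}$ and $g_2=f_{\sigma,\tau}$. Apply \eqref{series} to $X$ with $g=g_1+g_2$, and to $W(g_2)X$ with $g=g_1$. Subtracting, we get
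\begin{align*}
&(X,\psi)-\ee^{-\|g_2\|^2/2}(W(g_2)X,\psi)\\
&\qquad=\ee^{-\|g_1+g_2\|^2/2}\sum_{n_1\ge0,\,n_2\ge1}\frac{(-1)^{n_1+n_2}}{n_1!\,n_2!}\big(W(g_1+g_2)X,b(g_1)^{n_1}b(g_2)^{n_2}\psi\big).
\end{align*}
Let $X$ and $\psi\in\Ran Q_\lambda$ be unit vectors. By Proposition \ref{pt} the sum is bounded by
$$\sum_n\big((x(g_1)+x(g_2))^n-x(g_1)^n\big)\le Cx(g_2)\le C\tau^{1/2}.$$
This proves \eqref{ov2}.
\qed
When $\kappa\lambda>\tau_1$ the bound \eqref{ov1} is trivial. So it holds for all $\lambda>0$ if $X\in\FF_{\tau_1}$.

\begin{lemma}\label{tail}
Let $\Phi\in\DD$. For small $\tau$ and $\kappa\lambda\le\tau$,
$$\|Q_\lambda(1-\PP_\tau)\Phi\|\le C(c_1+c_n)^{1/2}\,\tau^{1/4}\lambda^{\gamma/2}.$$
Here $c_1,c_n$ are the constants of Definition \ref{irreg}, and $n$ depends only on an upper bound for $\gamma$.
\end{lemma}
\proof
Let $\sigma=\kappa\lambda$ and $\tau_j=\max(2^{-j}\tau,\sigma)$ for $j\ge0$. The vector $(1-\PP_\tau)\Phi$ is the sum of the vectors $(\PP_{\tau_j}-\PP_{\tau_{j-1}})\Phi$, $j\ge1$, and $(1-\PP_\sigma)\Phi$. Let $X$ be one of these, and let $r$ be $\tau_j$ or $\sigma$ accordingly. Then $X$ has no photon in $\{\sigma\le|k|<r\}$, and $\|X\|^2\le2c_1r$. It suffices to prove the bound for $X$ with $r^{1/4}$ in place of $\tau^{1/4}$.

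Choose $\epsilon\le1/(4\gamma+4)$ and $n\ge(\gamma+1)/\epsilon$, and let $\mathcal S=\{r\le|k|<r^\epsilon\}$. Write $X=\sum_{j<n}X_j+X'$, where $X_j$ has exactly $j$ photons in $\mathcal S$ and $X'$ has at least $n$. Then $\|X'\|^2\le c_nr^{\epsilon n}\le c_nr^{\gamma+1}$. So \eqref{ov1} gives $\|Q_\lambda X'\|\le Cc_n^{1/2}r^{1/2}\lambda^{\gamma/2}$.

For $j<n$ and a unit vector $\psi\in\Ran Q_\lambda$ we have
$$(X_j,\psi)=\frac1{\sqrt{j!}}\int_{\mathcal S^j}\big(X_j(k),a(k_1)\cdots a(k_j)\psi\big)\dd k,\qquad\int_{\mathcal S^j}\|X_j(k)\|^2\dd k=\|X_j\|^2,$$
where $X_j(k)$ has no photon in $\{\sigma\le|k|<r^\epsilon\}$. Expand $a=b+f$ and use \eqref{series} with $g=f_{\sigma,r^\epsilon}$. Since $\sum_l(l+n)!\,4^{-l}/l!<\infty$, Proposition \ref{pt} bounds the integrand by
$$C(\lambda/r^\epsilon)^{\gamma/2}\,\|X_j(k)\|\prod_{i=1}^j\big(|f(k_i)|+|k_i|^{-1}\big).$$
The Schwarz inequality now gives
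$$\|Q_\lambda X_j\|\le Cc_1^{1/2}\,r^{1/2-\epsilon\gamma/2}\,|\log r|^{n/2}\,\lambda^{\gamma/2}\le Cc_1^{1/2}r^{1/4}\lambda^{\gamma/2}.$$
Summation over the geometric sequence of values of $r$ completes the proof.
\qed

\subsection{Proof of Theorem \ref{main}}
{\it Step 1.} Let $\Phi\in\FF_{\tau_1}$ be a unit vector, with $\tau_1\le\tau_0$. Fix $\tau\le\tau_1$. For large $t$ put
$$L=(\log\tau)^2,\qquad\lambda=L/t,\qquad\sigma=\kappa\lambda,\qquad\Phi^\tau=W(-f_\tau)\Phi,\qquad\zeta=\ee^{-\|f_{\sigma,\tau}\|^2/2}.$$
Note that $W(f_{\sigma,\tau})\Phi=W(f_\sigma)\Phi^\tau$. We have three estimates:
\begin{align*}
\|(1-Q_\lambda)\ee^{-tH}\Phi\|&\le\sum_{j\ge0}\ee^{-2^jL}\|Q_{2^{j+1}\lambda}\Phi\|\le C\ee^{-L/2}(\tau_1t)^{-\gamma/2},\\
\|Q_\lambda\ee^{-tH}(\Phi-\zeta W(f_\sigma)\Phi^\tau)\|&\le C\tau^{1/2}L^{\gamma/2}(\tau_1t)^{-\gamma/2},\\
\|(1-Q_\lambda)\ee^{-tH}\zeta W(f_\sigma)\Phi^\tau\|&\le\zeta\ee^{-L}\le C\ee^{-L}L^{\gamma/2}(\tau t)^{-\gamma/2}.
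\end{align*}
The first uses \eqref{ov1} and the second \eqref{ov2}. By the choice of $L$,
\begin{equation}\label{reduce}
\|\ee^{-tH}\Phi-\zeta\,\ee^{-tH}W(f_\sigma)\Phi^\tau\|\le C\tau^{1/4}(\tau_1t)^{-\gamma/2}.
\end{equation}

Let $t\to\infty$. The product $\sigma t=\kappa L$ is fixed, and $\ee^{-t(H_v(P)-E)}\to\Theta$ strongly. So \eqref{compare} gives
$$\|\ee^{-tH}W(f_\sigma)\Phi^\tau\|=\|\Theta\Phi^\tau\|\,\|\xi_t\|+o(1).$$
By \eqref{xi},
$$\zeta^2\|\xi_t\|^2=\ee^{d(\tau)}\mathcal N(2t)\exp\Big(-\int_{|k|\ge\sigma}f^2\ee^{-2t\omega_v}\dd k\Big)=\ee^{d(\tau)}\mathcal N(2t)\big(1+O(\ee^{-4L})\big).$$
Both $\zeta$ and $\mathcal N(2t)^{1/2}$ are of order $t^{-\gamma/2}$. Together with \eqref{reduce} this yields
\begin{equation}\label{final}
\limsup_{t\to\infty}\Big|\frac{\|\ee^{-tH}\Phi\|}{\mathcal N(2t)^{1/2}}-\ee^{d(\tau)/2}\|\Theta\Phi^\tau\|\Big|\le C\tau^{1/4}\tau_1^{-\gamma/2}.
\end{equation}
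The first term inside the modulus does not depend on $\tau$, and the second does not depend on $t$. Hence both converge, as $t\to\infty$ and $\tau\to0$ respectively, to a common finite limit $Z(\Phi)^{1/2}$. This proves \eqref{time} and \eqref{Zformula} for such $\Phi$.

{\it Step 2.} If $\|Q_\lambda X\|\le\alpha\lambda^{\gamma/2}$ for small $\lambda$, then a dyadic decomposition shows that
\begin{equation}\label{dyadic}
\limsup_{t\to\infty}\mathcal N(2t)^{-1/2}\|\ee^{-tH}X\|\le C\alpha .
\end{equation}
Let $\Phi\in\DD$, and apply this to $X=(1-\PP_\tau)\Phi$ by means of Lemma \ref{tail}. It follows that the limit \eqref{time} exists, and that
\begin{equation}\label{Zapprox}
|Z(\Phi)^{1/2}-Z(\PP_\tau\Phi)^{1/2}|\le C(c_1+c_n)^{1/2}\tau^{1/4}.
\end{equation}
Karamata's Tauberian theorem \cite[XIII.5]{fel} turns \eqref{time} into \eqref{energy}.

{\it Step 3.} By \eqref{Zformula} and \eqref{Zapprox}, $Z$ is a pointwise limit of nonnegative quadratic forms of rank at most $\dim\Ran\Theta$. So its rank is at most this number. Conversely, let $\Psi\in\Ran\Theta$ be a unit vector, and take $\Phi=W(f_\tau)\PP_\tau\Psi$ and $\tau_1=\tau$ in \eqref{final}. Then
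$$Z(\Phi)^{1/2}\ge\ee^{d(\tau)/2}\big(\|\Theta\PP_\tau\Psi\|-C\tau^{1/4}\big).$$
For small $\tau$ this is positive for all such $\Psi$, since $\Ran\Theta$ is finite dimensional. The rank is therefore exactly $\dim\Ran\Theta$.
\qed

\section{The Bloch--Nordsieck formula}
\subsection{Sudden transfer of momentum}
Let $P'$ be regular, $w=\nabla E(P')$, and let $\Psi$ be a normalized ground state of $H_w(P')$. It describes a dressed electron of velocity $w$. A sudden transfer of momentum $q$ acts as $\ee^{iq\cdot x}$. This operator commutes with the photon field and identifies the fiber at $P'$ with the fiber at $P=P'+q$. Hence the probability that the energy afterwards exceeds its least possible value by at most $\lambda$ is
$$p_\Psi(\lambda)=\big\|\one_{[E(P),E(P)+\lambda]}(H_w(P))\Psi\big\|^2 .$$

\begin{theorem}\label{bnthm}
{\bf (Bloch--Nordsieck formula)} Let $e\in\RR$, and let $P,P'$ be regular, with velocities $v,w$. Then, with $\gamma=\gamma(v,w)$,
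$$p_\Psi(\lambda)=\Big(\frac{c\,Z(\Psi)}{\Gamma(1+\gamma)}+o(1)\Big)\lambda^\gamma,\qquad\lambda\downarrow0 .$$
If $P'$ is $(M,\beta)$-regular, there is $\delta>0$ such that for every $(M,\beta)$-regular $P$ with $|P-P'|<\delta$ we have $Z(\Psi)>0$ for some ground state $\Psi$ of $H_w(P')$.
\end{theorem}
\proof
The formula follows from Theorems \ref{gs} and \ref{main}. Suppose that the second statement fails along $(M,\beta)$-regular momenta $P_j\to P'$, with forms $Z_j$ and velocities $v_j$. By \eqref{parab} and semiconcavity, $v_j\to w$. Hence $\gamma(v_j,w)\to0$ and $\|\theta^{(j)}-\theta'\|_*\to0$, where $\theta^{(j)}=eG+kf_{v_j}$ and $\theta'=eG+kf_w$.

Let $\Psi_j$ be a normalized ground state of $H_{v_j}(P_j)$. Lemma \ref{domain}(2) gives
$$(\Psi_j,(H_w(P')-E(P'))\Psi_j)\to0.$$
The projection $\mathcal P$ in \eqref{tight} may be built from $\theta'$, and it then serves for all large $j$. So a subsequence of the $\Psi_j$ converges weakly to a nonzero ground state $\Psi$ of $H_w(P')$.

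Use \eqref{Zapprox} and \eqref{final} with $\tau_1=\tau$; the constants are uniform in $j$. For fixed $\tau$ the function $f_\tau$ tends to zero in $L^2$ as $j\to\infty$. We obtain
$$\liminf_jZ_j(\Psi)^{1/2}\ge\|\PP_\tau\Psi\|^2-C\tau^{1/4}.$$
This is positive for small $\tau$, a contradiction.
\qed
By Theorem \ref{ae}, almost every regular $P'$ is a point of density of the $(M,\beta)$-regular momenta for some $M,\beta$. At any coupling, the coefficient is thus positive for most small transfers.

\subsection{Weak coupling}
\begin{theorem}\label{weak}
Given $M$, $\beta$ and $p$, there is $e_0>0$ such that the following holds for $|e|\le e_0$. Let $P,P'$ be $(M,\beta)$-regular with $|P|,|P'|\le p$. Then their dressed ground states are non-degenerate, and
$$Z(\Omega)=1+O(e^2)\quad(w=0),\qquad Z(\Psi)=1+O(|e|)\quad(w=\nabla E(P')),$$
where $\Psi$ is the normalized ground state of $H_w(P')$.
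\end{theorem}
\proof
By \eqref{gsbound}, every normalized dressed ground state has expected photon number $O(e^2)$. So it lies within $O(|e|)$ of a multiple of $\Omega$, and it is unique up to a phase.

Let $\Psi_P$ be the one at $P$. Expanding the coherent vector and using \eqref{gsbound}, we find, uniformly in $\tau$ and $|w|\le\beta$,
$$\ee^{d(\tau)/2}(W(-f_\tau)\Omega,\Psi_P)=\sum_{n\ge0}\frac{(-1)^n}{n!}(\Omega,a(f_\tau)^n\Psi_P)=(\Omega,\Psi_P)+O(e^2).$$
By \eqref{Zformula}, $Z(\Omega)=1+O(e^2)$ for all such $w$.

Choose the phase of $\Psi$ so that $\|\Psi-\Omega\|=O(|e|)$. Its constants in Definition \ref{irreg} are $c_n=O(e^{2n})$. For a fixed small $\tau$, apply \eqref{ov1} to $\PP_\tau\Psi-\Omega$ and Lemma \ref{tail} to $(1-\PP_\tau)\Psi$. Then \eqref{dyadic} gives $Z(\Psi-\Omega)^{1/2}=O(|e|)$.
\qed

\begin{corollary}\label{vacuum}
{\bf (The electron propagator)} The asymptotic formula
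$$(\Omega,\ee^{-tH(P)}\Omega)\sim z(P)\,t^{-\gamma}\ee^{-tE(P)},\qquad\gamma=\frac{e^2}{4\pi^2}\Big(\frac1{|v|}\log\frac{1+|v|}{1-|v|}-2\Big),$$
holds with $z(P)>0$ in the following cases.
\begin{description}
\item[(1)] For {\rm(SR)}: given $p,\delta>0$, for all small $e$ and all $|P|\le p$ outside a set of measure $\delta$.
\item[(2)] For {\rm(NR)} with $m=1$ and $\rho=1$: for all small $e$ and every $|P|\le1/4$.
\end{description}
\end{corollary}
\proof
Case (1) follows from Theorems \ref{ae}, \ref{main} and \ref{weak}. In case (2), Fr\"ohlich and Pizzo \cite{fp} proved that for small $e$ the function $E$ is twice differentiable and convex on $|P|<1/3$. So \eqref{parab} holds for $|P|\le1/4$ with an $M$ independent of $e$. The bound \eqref{cone} holds with $\beta=1/4$, and the same theorems apply.
\qed

\section{Concluding remarks}
\subsection{Absence of a pole}
If $e\ne0$ and $P$ is regular with $v\ne0$, then $\gamma(v,0)>0$. Since $\DD$ is dense, \eqref{energy} shows that $E(P)$ is not an eigenvalue of $H(P)$. More generally, $H_w(P)$ has a ground state exactly when $w=v$. For (SR) we have $H(P)\ge|P|/2-C$, so at every coupling $v\ne0$ on a set of positive measure.

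Corollary \ref{vacuum}(1) gives the asymptotics of the oscillatory path integral \eqref{fk}, including its power correction. For $w=0$, Theorem \ref{main} also provides a substitute for the convergence of $\ee^{-t(H-E)}\Phi$ to a ground state, on which the constructions for the confined model in \cite{hir14} rest.

\subsection{What is not covered}
We do not prove that every momentum is regular; \eqref{parab} would fail at a level crossing. At large coupling $Z$ is nonzero, but we do not exclude that it vanishes on the particular vector $\Omega$. The case $m=0$ of \cite{hir14} is not treated, because the expansions of the square root use $s\ge m^2>0$. Spin is not included either.

\appendix
\section{Proof of Lemma \ref{domain}}
{\bf Self-adjointness of $K$.} Let $\chi_\ell=\chi(N/\ell)$, where $\chi$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We use the following criterion. Let $L$ be symmetric and bounded below on $\CC$, with $L\chi_\ell$ bounded and $\|[\chi_\ell,[\chi_\ell,L]]\|\to0$. Then $L$ is essentially self-adjoint. Indeed, normalize $L\ge1$ and let $u\perp L\CC$. Then
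$$0={\rm Re}(u,L\chi_\ell^2u)=(\chi_\ell u,L\chi_\ell u)+\tfrac12(u,[\chi_\ell,[\chi_\ell,L]]u)\ge\|\chi_\ell u\|^2-o(1),$$
so $u=0$.

The operator $\Pi$ is $O(N+1)$. Its part which does not commute with $N$ changes $N$ by one and is $O(\sqrt{N+1})$. Hence $[\chi_\ell,\Pi]=O(\ell^{-1/2})$ and $[\chi_\ell,[\chi_\ell,\Pi]]=O(\ell^{-3/2})$, and both are supported in $N\le2\ell+1$. So $[\chi_\ell,[\chi_\ell,K]]=O(\ell^{-1/2})$, and the criterion applies to $K$.

{\bf Number weights.} Let $F=(\ell+\min(N,n))^r$. Then $F\Pi F^{-1}=\Pi+X$ with $\|X\|\le C_r\ell^{-1/2}$, uniformly in $n$. For large $\ell$, $s\ge m^2$ and $u\in\CC$ it follows that
$${\rm Re}(Fu,F(K+s)u)\ge(s-C\|X\|^2)\|Fu\|^2\ge\tfrac s2\|Fu\|^2 .$$
Thus $\|FR_sF^{-1}\|\le2/s$. Letting $n\to\infty$ gives the weighted resolvent bound. By \eqref{root}, $T(K)\CC\subset\CC$.

{\bf Self-adjointness of $\HH$.} The lower bound follows from $\pm\phi(\eta)\le\frac12\Hf+C$. By \eqref{elem},
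$$[\chi_\ell,[\chi_\ell,R_s]]=2R_s[\chi_\ell,K]R_s[\chi_\ell,K]R_s-R_s[\chi_\ell,[\chi_\ell,K]]R_s=O(\ell^{-1/2}s^{-2}).$$
So $[\chi_\ell,[\chi_\ell,\HH]]=O(\ell^{-1/2})$ in both models, and the criterion applies to $\HH$. This proves (1).

{\bf Continuity.} Write $\Pi'=\Pi-X$. Then $\|Xu\|\le C\delta\|(\Hf+1)^{1/2}u\|$ and $K'-K=-\Pi'\cdot X-X\cdot\Pi$. For (NR) this proves (2).

For (SR) we first note that
$$\sum_\mu[\Pi_\mu,[\Pi_\mu,\Hf]]=-\phi(|k|\,k\cdot\theta)-2\int|k||\theta|^2\dd k\ge-m^2(\Hf+\ell)$$
for large $\ell$. Hence ${\rm Re}((\Hf+\ell)u,(K+s)u)\ge\frac s2(u,(\Hf+\ell)u)$ on $\CC$, and therefore
$$\|XR_su\|\le C\delta s^{-1}\|(\Hf+1)^{1/2}u\| .$$
The spectral theorem gives $\|\Pi R_su\|\le Cs^{-3/4}\|(T(K)+1)^{1/2}u\|$. The same bounds hold for the primed operators. Insert them in
$$T(K')-T(K)=\int R_s'(K'-K)R_s\dd\nu(s).$$
Since $s^{-7/4}$ is $\nu$-integrable, we get $\pm(\HH'-\HH)\le C\delta(\HH+\HH'+C)$. For small $\delta$ this implies (2).
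\qed

\begin{thebibliography}{99}
\bibitem{bn} F. Bloch and A. Nordsieck, Note on the radiation field of the electron, {\it Phys. Rev.} {\bf 52} (1937), 54--59.
\bibitem{cf} T. Chen and J. Fr\"ohlich, Coherent infrared representations in non-relativistic QED, {\it Proc. Sympos. Pure Math.} {\bf 76} (2007), 25--45.
\bibitem{cfp} T. Chen, J. Fr\"ohlich and A. Pizzo, Infraparticle scattering states in nonrelativistic QED II. Mass shell properties, {\it J. Math. Phys.} {\bf 50} (2009), 012103.
\bibitem{dp} W. Dybalski and A. Pizzo, Coulomb scattering in the massless Nelson model III. Ground state wave functions and non-commutative recurrence relations, {\it Ann. Henri Poincar\'e} {\bf 19} (2018), 463--514.
\bibitem{fel} W. Feller, {\it An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed., Wiley, 1971.
\bibitem{fr} J. Fr\"ohlich, On the infrared problem in a model of scalar electrons and massless, scalar bosons, {\it Ann. Inst. H. Poincar\'e A} {\bf 19} (1973), 1--103.
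\bibitem{fp} J. Fr\"ohlich and A. Pizzo, Renormalized electron mass in nonrelativistic QED, {\it Commun. Math. Phys.} {\bf 294} (2010), 439--470.
\bibitem{fut} S. Futakuchi, The sharp leading asymptotics of the self-energy of the spinless Pauli--Fierz model, arXiv:2610.34122.
\bibitem{gll} M. Griesemer, E. H. Lieb and M. Loss, Ground states in non-relativistic quantum electrodynamics, {\it Invent. Math.} {\bf 145} (2001), 557--595.
\bibitem{hh} D. Hasler and I. Herbst, Absence of ground states for a class of translation invariant models of non-relativistic QED, {\it Commun. Math. Phys.} {\bf 279} (2008), 769--787.
\bibitem{hs} D. Hasler and O. Siebert, Ground states for infrared renormalized translation-invariant non-relativistic QED, preprint (2022).
\bibitem{hir07} F. Hiroshima, Fiber Hamiltonians in non-relativistic quantum electrodynamics, {\it J. Funct. Anal.} {\bf 252} (2007), 314--355.
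\bibitem{hir14} F. Hiroshima, Functional integral approach to semi-relativistic Pauli--Fierz models, {\it Adv. Math.} {\bf 259} (2014), 784--840; arXiv:1304.4735.
\bibitem{km} M. K\"onenberg and O. Matte, The mass shell in the semi-relativistic Pauli--Fierz model, {\it Ann. Henri Poincar\'e} {\bf 15} (2014), 863--915; arXiv:1204.5123.
\bibitem{lms} M. Loss, T. Miyao and H. Spohn, Lowest energy states in nonrelativistic QED: atoms and ions in motion, {\it J. Funct. Anal.} {\bf 243} (2007), 353--393.
\bibitem{ms} T. Miyao and H. Spohn, Spectral analysis of the semi-relativistic Pauli--Fierz Hamiltonian, {\it J. Funct. Anal.} {\bf 256} (2009), 2123--2156.
\bibitem{sas} I. Sasaki, A short remark on the polaron in the semi-relativistic Pauli--Fierz model, arXiv:1304.0051.
\bibitem{sch} B. Schroer, Infrateilchen in der Quantenfeldtheorie, {\it Fortschr. Phys.} {\bf 11} (1963), 1--32.
\bibitem{yfs} D. R. Yennie, S. C. Frautschi and H. Suura, The infrared divergence phenomena and high-energy processes, {\it Ann. Phys.} {\bf 13} (1961), 379--452.
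\end{thebibliography}
\end{document}
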